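\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Global entropy solutions and dense non-uniqueness for generic multi-dimensional systems of conservation laws}
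\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider systems of $N\ge2$ conservation laws in dimension $d\ge 2$ with a uniformly convex entropy, whose fastest speed in one direction is simple. For a set of fluxes which is open and dense in the $C^1$ topology, and in which smooth fluxes are dense, we prove that an $L^2$-dense set of initial data, of arbitrary size, generates infinitely many global weak solutions satisfying the local entropy inequality. This carries the density theorem of Chen--Vasseur--Yu from gas dynamics to generic systems. For a dense set of $C^1$ fluxes we obtain more: every non-constant $L^2$ datum has infinitely many global solutions satisfying the integral form of the entropy inequality. The proof shows that small oscillations of the flux allow one to convex integrate a stress of dry friction type. Such a stress yields subsolutions of bounded variation, and a De Giorgi argument shows that they are continuous almost everywhere.
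\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The evolution of $N$ conserved quantities $U=U(t,x)\in\R^N$ in the periodic box $\T^d$ is described by the Cauchy problem
\begin{equation}\label{cl}
\partial_tU+\sum_{j=1}^d\partial_jF^j(U)=0,\qquad U|_{t=0}=U^0 .
\end{equation}
In this paper $N\ge2$ and $d\ge2$. We suppose that the system has an entropy $\eta$ with entropy flux $q$, that is, $\nabla q^j=\nabla\eta\cdot DF^j$. The entropy is smooth and is fixed once and for all. With $\jp U=(1+|U|^2)^{1/2}$, we assume
\begin{equation}\label{eta}
\Lambda_0^{-1}\le D^2\eta\le\Lambda_0,\qquad \jp U|D^3\eta|\le\Lambda_0,\qquad \eta(0)=1,\qquad\nabla\eta(0)=0 .
\end{equation}

Following Godunov \cite{Go}, let $W=\nabla\eta(U)$, and let $\phi^0$ be the Legendre transform of $\eta$. The systems with entropy $\eta$ are parametrized by potentials $\phi=(\phi^1,\dots,\phi^d)$:
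\begin{equation}\label{god}
U=\nabla\phi^0(W),\qquad F^j=\nabla\phi^j(W),\qquad q^j=W\cdot\nabla\phi^j(W)-\phi^j(W).
\end{equation}
Let $\cS^\infty$ be the space of smooth $\phi$ for which $|D^2\phi|$ and $\jp W|D^3\phi|$ are bounded. Let $\cS\subset C^2$ be its closure for the norm
\[
\|\phi\|=|\phi(0)|+|\nabla\phi(0)|+\sup|D^2\phi| .
\]
Up to additive constants, this norm measures the uniform distance between the matrices $DF^j$. We call its topology the $C^1$ topology on fluxes. Denoting by $\lambda_1\ge\dots\ge\lambda_N$ the eigenvalues of $DF^1$, we work in the open set
\[
\cS_*=\Big\{\phi\in\cS:\ \inf_{U}(\lambda_1-\lambda_2)>0\Big\}.
\]
Near a state where $\lambda_1$ is simple, any smooth system with a strictly convex entropy coincides with a system of this kind, after a normalization and a cut-off. No genuine nonlinearity is assumed, and there is no relation between $N$ and $d$.

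\subsection{Entropy solutions and main result.}
For smooth fluxes and smooth data, \eqref{cl} has a classical solution for a short time, and it generally breaks down; see \cite{Da}. One is thus led to weak solutions.

\begin{definition}\label{def sol}
Let $U^0\in L^2(\T^d)$. A function $U\in L^\infty(\R_+;L^2(\T^d))$ is a global weak solution of \eqref{cl} if, for all $\varphi\in C_c^\infty([0,\infty)\times\T^d)$,
\[
\iint\big(U\,\partial_t\varphi+F(U)\nabla\varphi\big)\,dx\,dt+\int U^0\varphi(0,\cdot)\,dx=0 .
\]
It is an entropy solution if moreover, whenever $\varphi\ge0$,
\begin{equation}\label{local}
\iint\big(\eta(U)\,\partial_t\varphi+q(U)\cdot\nabla\varphi\big)\,dx\,dt+\int\eta(U^0)\varphi(0,\cdot)\,dx\ge0 .
\end{equation}
It is admissible if
\begin{equation}\label{global}
\int_{\T^d}\eta(U(t))\,dx\le\int_{\T^d}\eta(U^0)\,dx\qquad\text{for all }t\ge0 .
\end{equation}
\end{definition}

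Weak solutions are weakly continuous in $L^2$, so it suffices to check \eqref{global} for a.e.\ $t$. Entropy solutions are admissible. For smooth fluxes, either condition forces a weak solution to coincide with the classical one while the latter exists \cite[Chapter V]{Da}.

For general systems in several dimensions there is no global existence theory. The $BV$ estimates on which the one-dimensional theory rests are false \cite{Ra}. Our main result gives global existence on a dense set of data, together with non-uniqueness, for generic systems.

\begin{theorem}\label{main}
There is an open and dense set $\mathcal G\subset\cS_*$ with the following property. For every $\phi\in\mathcal G$, every $U^0\in L^2(\T^d)$ and every $\varepsilon>0$, there is a datum $\widetilde U^0$ with
\[
\|\widetilde U^0-U^0\|_{L^2(\T^d)}<\varepsilon
\]
for which \eqref{cl} has infinitely many global entropy solutions. For each $\tau>0$, infinitely many of them are already distinct on $(0,\tau)$.
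\end{theorem}

Since $\mathcal G$ is open, smooth systems are dense in it. To our knowledge, this is the first large-data global existence theorem valid for an open set of multi-dimensional systems.

Data with infinitely many solutions are called wild. De Lellis and Sz\'ekelyhidi \cite{DS1,DS2} discovered them for the Euler equations, and Sz\'ekelyhidi and Wiedemann \cite{SW} proved that they are dense in the incompressible case. Chen, Vasseur and Yu \cite{CVY} proved density for isentropic gas dynamics, globally in time, with the condition \eqref{global}. For the same system, the local inequality \eqref{local} was obtained for short times by Chiodaroli and Feireisl \cite{CF}, and globally in time by Boutros and Markfelder \cite{BM}. All these proofs use the special algebra of the Euler equations, in particular their shear waves and the quadratic form of the momentum flux. Theorem \ref{main} shows that the conclusion does not depend on that structure.

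Other work concerns systems of two equations in one dimension. Kirchheim, M\"uller and \v Sver\'ak \cite{KMS} proposed to study them as differential inclusions. Non-unique solutions were constructed without an entropy condition in \cite{CVY1}. For the $p$-system with one entropy, they were recently constructed by Krupa \cite{Kr} and by Lorent and Peng \cite{LP}.

\subsection{The case of arbitrary data.}
If the flux is only required to be $C^1$, and admissibility is understood in the integral sense of \cite{SW,CVY}, then no datum needs to be excluded.

\begin{theorem}\label{main2}
There is a dense set $\mathcal G'\subset\cS_*$ with the following property. For every $\phi\in\mathcal G'$, every non-constant $U^0\in L^2(\T^d)$ and every $\tau>0$, problem \eqref{cl} has infinitely many global admissible weak solutions which satisfy $\partial_t\eta(U)+\Div q(U)\le0$ in $(\tau,\infty)\times\T^d$.
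\end{theorem}

\begin{remark}[Scope]
Our perturbations of the flux are small in $C^1$ but large in $C^2$. We do not know whether Theorem \ref{main} holds generically in a finer topology, and it says nothing about any one prescribed system. The solutions lie in $L^\infty_tL^2_x$ and are not claimed to be bounded. The fluxes in Theorem \ref{main2} cannot be smooth, because of weak-strong uniqueness. In that theorem we do not obtain the local inequality on the initial interval $(0,\tau)$.
\end{remark}

\subsection{Main ideas of the proof.}
As in \cite{CVY}, we first enlarge the family of stresses that can be convex integrated, and then construct subsolutions with such a stress. For a general system, the stress of a mollified viscous limit is of order one near shocks, and we have no means of absorbing it. We use instead solutions of
\begin{equation}\label{friction}
\partial_tU+\Div\big(\bar F(U)+S\big)=0,\qquad S=-\kappa\jp U\frac{\nabla U}{|\nabla U|},
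\end{equation}
where $\bar F$ is close to $F$ and $\kappa$ is small. This stress is of dry friction type. It is uniformly small, even across shocks, and yet it gives a bound on the total variation.

\subsubsection*{Convex integration with an oscillating flux}
We add to the potential an oscillation of size $\delta\epsilon^2$ and wavelength $\epsilon$ in state space. For $\delta$ fixed, oscillations of $U$ of amplitude $O(\epsilon)$ can then produce any stress of order $\epsilon$, at an entropy cost of order $\epsilon^2$. We can also dilute these oscillations. This gives every stress of size $\kappa=L\theta$ at a cost $\theta$, for all small $\theta$, with $L$ of order $1/\epsilon$. Because $L$ is large, the dissipation in \eqref{friction} pays for the errors made in transporting the extra entropy. That is how the local inequality is kept.

The idea of designing a nonlinearity so that convex integration applies is due to M\"uller and \v Sver\'ak \cite{MS}; see also \cite{Sz,CDK,Kr}. Our Lemma \ref{anchor} is a variant of their stable $T_N$ configurations. The principle that wiggles act as dry friction is known for gradient flows \cite{ACJ}.

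\subsubsection*{Construction of entropy compatible subsolutions}
Convex integration needs open sets on which the subsolution is nearly constant, and a $BV$ bound does not provide them. We show that solutions of \eqref{friction} are continuous at their Lebesgue points. Close to a constant state, friction dominates the hyperbolic term. Away from it, the hyperbolic term is the divergence of the relative entropy flux. These two facts allow a De Giorgi iteration on the relative entropy, similar to the one of \cite{DGK} for the scalar total variation flow.

\subsubsection*{Density of wild data}
The solutions obtained in this way carry a small excess of entropy at time zero. For Theorem \ref{main} we remove it by a shift in time, as in \cite{CVY}. For Theorem \ref{main2} we use oscillations at infinitely many scales. The dissipation in \eqref{friction} then creates the excess in finite time, starting from zero.

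\medskip
Section \ref{s2} constructs the perturbation of the flux and identifies the stresses it can absorb. Section \ref{s3} contains the convex integration. Theorem \ref{main} is proved in Section \ref{s4}, and Theorem \ref{main2} in Section \ref{s5}.

\section{Building blocks for convex integration}\label{s2}

Let $\M=\R^{(N+1)\times(d+1)}$. We write the columns of $Z\in\M$ as $Z^\alpha=(A^\alpha,E^\alpha)\in\R^N\times\R$, $0\le\alpha\le d$. For a tuple $\psi=(\psi^0,\dots,\psi^d)$ of $C^2$ functions, let $G_\psi(Y)\in\M$ be the matrix with columns
\[
G_\psi^\alpha(Y)=\big(\nabla\psi^\alpha(Y),\ Y\cdot\nabla\psi^\alpha(Y)-\psi^\alpha(Y)\big),
\]
and let $K_\psi$ be the range of $G_\psi$. A system $\phi$ is regarded as such a tuple by adjoining $\phi^0$. By \eqref{god}, the columns of $G_\phi(W)$ are $(U,\eta)$ and $(F^j,q^j)$. So \eqref{cl} and the entropy inequality say that a field $Z$ with values in $K_\phi$ satisfies $\Div Z=(0,-\mathfrak m)$ with $\mathfrak m\ge0$. Here the divergence is taken row by row in $y=(t,x)$.

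\subsection{Flexible sets}
A segment $[Z_0,Z_1]$ is \emph{admissible} if $Z_1-Z_0$ has a nontrivial kernel. A \emph{laminate in $\cO$} is a probability measure obtained from a Dirac mass by finitely many splittings. Each splitting replaces an atom by the two endpoints of an admissible segment through it, contained in $\cO$, without changing the barycenter.

\begin{definition}
A bounded open set $\cO\subset\M$ is flexible for $\psi$ if each of its points is the barycenter of laminates $\pi$ in $\cO$ with $\int\dist(\cdot,K_\psi)\,d\pi$ arbitrarily small. The union of all flexible sets is denoted by $\cR(\psi)$.
\end{definition}

For $P\in\M$ with columns $(A^\alpha,E^\alpha)$, set $\mathcal D_P(Y)=\psi^0(Y)-Y\cdot A^0+E^0$. A pair $(Y,\sigma)$ is a \emph{connection} of $P$ in the direction $j$ if
\begin{equation}\label{conn}
(G_\psi(Y)-P)^j=\sigma\,(G_\psi(Y)-P)^0,
\end{equation}
the matrix $D^2(\psi^j-\sigma\psi^0)(Y)$ is invertible, and $\mathcal D_P(Y)\ne0$. The segment $[P,G_\psi(Y)]$ is then admissible. The function $P\mapsto\mathcal D_P(Y)$ is affine and vanishes at $G_\psi(Y)$. Hence $(Y,\sigma)$ is also a connection of every point other than $G_\psi(Y)$ on the line through this segment.

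Given $\cO$, $j$ and a radius $R$, let $\cO^+$ consist of $\cO$ and of all points $(1-s)G_\psi(Y)+sP$, where $0<s\le1$, $P\in\cO$, and $(Y,\sigma)$ is a connection of $P$ in the direction $j$ with $|Y|<R$.

\begin{lemma}\label{flex}
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\cR(\psi)$ is open, and each of its compact subsets lies in a flexible set. It contains every admissible segment whose endpoints it contains.
\item If $\cO$ is open, so is $\cO^+$. If $\cO$ is flexible, so is $\cO^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A finite union of flexible sets is flexible. If the endpoints of an admissible segment lie in a flexible set, so do those of its small translates. Adding these translates to the set keeps it flexible.

(ii) Let $Z=(1-s)G_\psi(Y)+sP$ be as above. Differentiate \eqref{conn}, written for $Z$, with respect to $(Y,\sigma)$, and subtract from the last row the scalar product of $Y$ with the other rows. The result is block triangular, with diagonal blocks $D^2(\psi^j-\sigma\psi^0)(Y)$ and $\mathcal D_Z(Y)$. By the implicit function theorem, every $Z'$ near $Z$ has a connection $(Y',\sigma')$ near $(Y,\sigma)$. Then $P'=G_\psi(Y')+(Z'-G_\psi(Y'))/s$ lies in $\cO$, so $Z'\in\cO^+$. Finally, $Z$ splits within $\cO^+$ between $P$ and a point arbitrarily close to $K_\psi$. This gives the last assertion.
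\end{proof}

We shall use one change of variables. Given tuples $\phi,\hat\phi$, a point $W_0$ and $\ell>0$, set
\begin{equation}\label{resc}
\psi(Y)=\ell^{-2}\big(\phi(W_0+\ell Y)-\hat\phi(W_0)-\ell\,\nabla\hat\phi(W_0)\cdot Y\big).
\end{equation}
Let $\cT_{W_0,\ell}$ act on each column by $(A,E)\mapsto(\ell A,\ \ell W_0\cdot A+\ell^2E)$. A direct computation gives $G_\phi(W_0+\ell Y)=G_{\hat\phi}(W_0)+\cT_{W_0,\ell}G_\psi(Y)$. Since $\cT_{W_0,\ell}$ is an invertible row operation, it preserves kernels. Therefore
\begin{equation}\label{inv}
\cR(\phi)=G_{\hat\phi}(W_0)+\cT_{W_0,\ell}\,\cR(\psi).
\end{equation}

\subsection{Constant coefficient problem}
Fix $\Lambda\ge\Lambda_0$. In the rest of this section, $c,C>0$ depend only on $N,d,\Lambda$, and $\delta>0$ is small in terms of the same quantities.

Let $\mathcal B$ be the compact set of tuples $B=(B^0,\dots,B^d)$ of symmetric matrices such that $|B^\alpha|\le\Lambda$, $B^0\ge\Lambda^{-1}$, and the two largest eigenvalues of $(B^0)^{-1}B^1$ differ by at least $\Lambda^{-1}$. Eigenvectors of $(B^0)^{-1}B^j$ are always taken orthonormal for the scalar product given by $B^0$. Put $\psi_B^\alpha(Y)=\frac12Y\cdot B^\alpha Y$ and $G_B=G_{\psi_B}$. Let $\sD(r)\in\M$ have columns $(0,\frac12r\cdot B^\alpha r)$. If $t$ is a random variable with mean $\bar t$ and variance $\varsigma$, then
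\begin{equation}\label{var}
\mathbb E\,G_B(Y+tr)=G_B(Y+\bar tr)+\varsigma\,\sD(r).
\end{equation}
If $B^jr=\lambda B^0r$, then the column $G_B^j-\lambda G_B^0$ is constant along $Y+\R r$.

\begin{lemma}[A stable flexible set]\label{anchor}
Let $B\in\mathcal B$ and $j\in\{1,2\}$. Let $r$ be a unit eigenvector for the largest eigenvalue $\lambda$ of $(B^0)^{-1}B^j$. Let $O\in\M$ satisfy $O^0=O^j=0$ and $|O|\le\delta$. There is a smooth tuple $h$ with $h^0=0$, supported in a ball $\{|Y|<C_0\}$ with $C_0=C_0(N,d,\Lambda)$, such that $\|h\|_{C^3}\le C\delta$ and the following holds. If
\[
\|\psi-\psi_B-h\|_{C^2(\{|Y|\le C_0\})}\le\delta^4,
\]
then the open ball $\cO$ of radius $\delta^4$ centered at $P_*=\sD(r)+O$ is contained in $\cR(\psi)$.
\end{lemma}

\begin{proof}
{\bf Step 1: construction of $h$.} List as $\bar M_1,\dots,\bar M_{n_0}$ all matrices $\bar M$ of the following form. Each column $\bar M^\alpha$, $\alpha\neq j$, is $\pm\delta$ times a coordinate vector, and $\bar M^j=\sigma\bar M^0$ with $\sigma\in\{\lambda+\delta,\lambda+2\delta\}$. For $X\in\M$ we have
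\begin{equation}\label{span}
\max_nX:\bar M_n=\delta\max_\sigma|X^0+\sigma X^j|_\infty+\delta\sum_{\alpha\ne0,j}|X^\alpha|_\infty\ge c\delta^2|X| .
\end{equation}
Fix $n$, and let $\sigma_n$ be the corresponding value of $\sigma$. Write $\bar M_n^0=(B^0v,e)$, and put $\varsigma=1+2e-v\cdot B^0v=1+O(\delta)$. Define
\[
Y_{n,+}=v+nr,\qquad Y_{n,-}=v-\frac{\varsigma}{n}\,r,
\]
and choose positive weights $w_\pm$ of sum one with $\sum w_\pm Y_{n,\pm}=v$. The variance along $r$ is $\varsigma$. By \eqref{var}, the matrix $\sum w_\pm(G_B(Y_{n,\pm})-P_*)$ is $O(\delta)$, and its column $0$ is $\bar M_n^0$. Moreover, column $j$ of $G_B(Y_{n,\pm})-P_*$ equals $\lambda$ times column $0$, up to $O(\delta)$.

The column $G_h^\alpha(Y)$ is an invertible linear function of $(h^\alpha(Y),\nabla h^\alpha(Y))$. We can thus prescribe values and gradients of size $O(\delta)$ for $h^1,\dots,h^d$ at $Y_{n,\pm}$, so that $M_{n,\pm}=G_{\psi_B+h}(Y_{n,\pm})-P_*$ satisfy
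\[
M_{n,\pm}^j=\sigma_nM_{n,\pm}^0,\qquad\sum w_\pm M_{n,\pm}=\bar M_n .
\]
The $2n_0$ points $Y_{n,\pm}$ are bounded by $C$ and separated by $c$. So there is $h$ with these values and gradients, with $\|h\|_{C^3}\le C\delta$, which is affine on a ball of radius $c$ about each point.

{\bf Step 2: connections.} Let $P\in\cO$ have columns $(A^\alpha,E^\alpha)$, and let $Y_*=Y_{n,\pm}$. Equation \eqref{conn} says that the function
\[
f_\sigma(Y)=\psi^j(Y)-\sigma\psi^0(Y)-Y\cdot(A^j-\sigma A^0)+E^j-\sigma E^0
\]
vanishes at $Y$ together with its gradient. By Step 1, this holds at $(Y_*,\sigma_n)$ when $\psi=\psi_B+h$ and $P=P_*$. In general, for $|\sigma-\sigma_n|\le C_1\delta^4$, we therefore have
\[
|\nabla f_\sigma(Y_*)|\le C(1+C_1)\delta^4,\qquad f_\sigma(Y_*)=-(\sigma-\sigma_n)\mathcal D_P(Y_*)+O(\delta^4).
\]
On the ball about $Y_*$ where $h$ is affine, $\mathcal D_P\ge\frac14$. Also $D^2f_\sigma\le-c\delta$ there, because $\sigma_n\ge\lambda+\delta$. Hence $f_\sigma$ has a maximum within $O(\delta^3)$ of $Y_*$, of value $f_\sigma(Y_*)+O(\delta^7)$. If $C_1$ is large, this value changes sign as $\sigma$ varies. So $P$ has a connection $(Y,\sigma)$ with
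\[
G_\psi(Y)-P=M_{n,\pm}+O(\delta^3).
\]

{\bf Step 3: flexibility.} By \eqref{span}, one of these differences $M=G_\psi(Y)-P$ satisfies $(P-P_*):M\ge c\delta^2|P-P_*|$. Thus
\[
|P-\tau M-P_*|^2\le|P-P_*|^2-2c\tau\delta^2|P-P_*|+C\tau^2 .
\]
It follows that $P'=P-\tau M\in\cO$ for some $\tau>0$ independent of $P$. Take $R=C_0$ in the definition of $\cO^+$. Then $P$ splits within $\cO^+$ into $P'$, with weight at most $1/(1+\tau)$, and a point as close to $G_\psi(Y)$ as we wish. Repeating the splitting at $P'$ makes the mass left in $\cO$ decay geometrically. Every other point of $\cO^+$ splits between a point of $\cO$ and a point close to $K_\psi$. So the open set $\cO^+$ is flexible.
\end{proof}

\subsection{Oscillations of the flux}
We now place copies of these functions throughout state space. We consider the following \emph{types} $(j,O)$. The first is $j=1$, $O=0$. In the others, $O$ has a single nonzero entry, equal to $\pm\delta$, in a column $\alpha\ge1$; we take $j=2$ if $\alpha=1$, and $j=1$ otherwise. For each type, choose a $c\delta^4$-net, with $c$ small, in the compact set of pairs $(B,r)$ of Lemma \ref{anchor}. This gives a family of tuples $h$, whose number is bounded by a power of $1/\delta$.

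Translate them so that their balls of radius $C_0$ are disjoint and lie in a cube $[-p/8,p/8]^N$, with $p$ a power of $1/\delta$. Let $H$ be the sum of the translates. Fix an exponent $a=a(N,d)$ so large that
\begin{equation}\label{T}
T:=\delta^{-a}\ge\delta^{-3}p\,(p\delta^{-5})^{N^2},\qquad\text{and set}\qquad\mu=T^{-12}.
\end{equation}
For $0<\epsilon\le\mu$ and $\ell_m=2^m\epsilon$, define
\[
h_{\delta,\epsilon}(W)=\sum_{m\ge0}\ \sum_{W'}\ell_m^2\,H\Big(\frac{W-W'}{\ell_m}\Big).
\]
The inner sum runs over $W'\in\ell_mp\,(\Z+\frac12)^N$ with $\frac23\le2^{-m}\jp{W'}\le\frac53$. The cubes $W'+\ell_m[-p/8,p/8]^N$ are disjoint. Indeed, centers belonging to $m$ and $m+1$ differ by at least $\ell_mp/2$ in each coordinate, and non-consecutive values of $m$ occupy separated shells. Hence $h_{\delta,\epsilon}\in\cS^\infty$, and
\begin{equation}\label{hb}
\|h_{\delta,\epsilon}\|\le C\delta,\qquad\jp W|D^3h_{\delta,\epsilon}|\le C/\epsilon .
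\end{equation}

For the rest of the section we assume that
\begin{equation}\label{H}
\begin{gathered}
\phi=\tilde\phi+h_{\delta,\epsilon}+f,\qquad\tilde\phi\in\cS^\infty,\qquad f\in\cS,\qquad\|f\|\le\mu,\qquad\epsilon\le\mu,\\
B(W):=(D^2\phi^0,D^2\tilde\phi)(W)\in\mathcal B\quad\text{and}\quad\epsilon\jp W|D^3\tilde\phi(W)|\le\mu\quad\text{for all }W .
\end{gathered}
\end{equation}
Fix a state $U_0$, with $W_0=\nabla\eta(U_0)$. Choose $m$ with $\frac34\le2^{-m}\jp{W_0}\le\frac32$. Let $\ell=\ell_m$, $B=B(W_0)$ and $\hat\phi=\phi-h_{\delta,\epsilon}$, and define $\psi$ by \eqref{resc}. By \eqref{eta} and \eqref{H}, the Hessian of $\hat\phi$ differs from $B$ by at most $C\mu T^3$ on the ball $|W-W_0|\le\ell T^3$. Consequently
\begin{equation}\label{err}
\big\|\psi-\psi_B-\ell^{-2}h_{\delta,\epsilon}(W_0+\ell\,\cdot)\big\|_{C^2(\{|Y|\le T^3\})}\le CT^{-3}\ll\delta^4 .
\end{equation}
In this ball, each tuple $h$ of our family is repeated along a translate of the lattice $p\Z^N$.

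Let $\bar\sD=\frac1N\sum_k\sD(r_k)$, where $(r_k)$ is an orthonormal basis. Its last row is $\frac1{2N}\tr((B^0)^{-1}B^\alpha)$, so it does not depend on the basis. Let $r^*$ be a unit eigenvector for the largest eigenvalue $\lambda_1$ of $(B^0)^{-1}B^1$. With $\gamma=1/(8\Lambda^3)$, put
\[
\sD_*=(1-\gamma)^2\,\sD(r^*)+(2\gamma-\gamma^2)\,\bar\sD,\qquad\varsigma=2T^2\epsilon^2\eta(U_0)/\ell^2\in[cT^2,CT^2].
\]
The last row of $\sD_*$ has the form $\frac12(1,\omega^1,\dots,\omega^d)$. Since $\lambda_1$ is simple, $\omega$ is a Lipschitz function of $B\in\mathcal B$. Our choice of $\gamma$ gives $c\le\lambda_1-\omega^1\le1/(2\Lambda)$. Thus
\begin{equation}\label{gap}
\dist\big(\omega^1,\operatorname{spec}((B^0)^{-1}B^1)\big)\ge c .
\end{equation}

\begin{lemma}\label{ball}
There is $c_1=c_1(N,d,\Lambda)>0$ such that $G_B(v)+\varsigma\sD_*+Z\in\cR(\psi)$ whenever $|v|\le1$ and $|Z|\le c_1\delta$.
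\end{lemma}

\begin{proof}
{\bf Step 1.} Fix a type $(j,O)$ and an eigenbasis $r_1,\dots,r_N$ of $(B^0)^{-1}B^j$, with $r_1$ belonging to the largest eigenvalue. We claim that
\begin{equation}\label{lam}
G_B(v)+\cT_{v,1}O+\sum_k\varsigma_k\sD(r_k)\in\cR(\psi)\qquad\text{if }|v|\le2\text{ and }\delta T^2\le\varsigma_k\le T^2/\delta .
\end{equation}
Take the element of the net closest to $(B,r_1)$, and let $\mathcal L$ be the lattice along which its tuple $h$ is repeated. At each $Y_s\in\mathcal L$ with $|Y_s|\le T^3/2$, apply \eqref{resc} to the tuples $\psi$ and $\psi_B$, with unit scale. By \eqref{err}, Lemma \ref{anchor} applies to the resulting tuple. Using \eqref{inv} and the identity $G_B(Y)=G_B(Y_s)+\cT_{Y_s,1}G_B(Y-Y_s)$, we find that
\begin{equation}\label{site}
G_B(Y)+\cT_{Y,1}O+\sD(r_1)\in\cR(\psi)\qquad\text{if }|Y-Y_s|\le c\delta^4 .
\end{equation}

By the pigeonhole principle, there is an integer $1\le i\le(p\delta^{-5})^{N^2}$ such that, with $b=iT/\delta$, all the vectors $br_k$ are within $c\delta^4/N$ of $p\Z^N$. By \eqref{T}, $T/\delta\le b\le\delta^2T^2/p$. Pick $Y_c\in\mathcal L$ with $|Y_c|\le Cp$, and write $v-Y_c=\sum\bar t_kr_k$.

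A probability on $\{-b,0,b\}$ with mean $\bar t$ and variance $\varsigma'$ exists as soon as $|\bar t|\,b\le\varsigma'+\bar t^2\le b^2$. So there are independent variables $t_k\in\{-b,0,b\}$ with means $\bar t_k$ and variances $\varsigma_1-1,\varsigma_2,\dots,\varsigma_N$. All values of $Y=Y_c+\sum t_kr_k$ are covered by \eqref{site}.

Let $\lambda$ be the eigenvalue of $r_k$. When only $t_k$ varies, column $j$ minus $\lambda$ times column $0$ of the matrix in \eqref{site} stays constant, because $O^0=O^j=0$. By Lemma \ref{flex}(i), we may average in $t_1,\dots,t_N$ successively without leaving $\cR(\psi)$. Then \eqref{var} gives \eqref{lam}.

{\bf Step 2.} Two matrices with the same column $0$ are joined by an admissible segment. So $\cR(\psi)$ is closed under convex combinations of such matrices. Let $|\varsigma'-\varsigma|\le1$. Give the weight $1-\gamma$ to the matrix
\[
G_B(v)+\varsigma'\big((1-\gamma)\sD(r^*)+\gamma\bar\sD\big),
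\]
which is of the form \eqref{lam} for the first type. Distribute the weight $\gamma$ among the matrices $G_B(v)+\cT_{v,1}O+\varsigma'\bar\sD$ of the other types. We obtain $G_B(v)+\varsigma'\sD_*+Z\in\cR(\psi)$ for all $|v|\le2$ and all $Z$ with $Z^0=0$ and $|Z|\le c\delta$.

Column $0$ of $G_B(v)+\varsigma'\sD_*$ is $(B^0v,\frac12v\cdot B^0v+\frac12\varsigma')$. A nonzero $Z^0$ can therefore be absorbed by changing $v$ and $\varsigma'$ by $O(|Z|)$. This changes the other columns by $O(|Z|)$, and the lemma follows.
\end{proof}

Next we dilute these states. It is essential here that the radius in Lemma \ref{ball} is linear in $\delta$.

\begin{lemma}\label{dilute}
For $0<s\le1$ and $|Z|\le c_1\delta/2$, the matrix $Z_s=(1-s)G_\psi(0)+s(\varsigma\sD_*+Z)$ belongs to $\cR(\psi)$.
\end{lemma}

\begin{proof}
Let $P=\varsigma\sD_*+Z$. By \eqref{err}, $|G_\psi(0)|\le C\delta$, and $|D^2\psi-B|\le C\delta$ on the unit ball. For $|v|\le1$ set
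\[
\Delta(v)=s^{-1}\big(G_\psi(sv)-G_\psi(0)\big).
\]
Its columns are $(B^\alpha v,0)+O(\delta|v|+|v|^2)$. We look for $v$ and $\sigma$ such that column $1$ of $\Delta(v)-P+G_\psi(0)$ equals $\sigma$ times column $0$.

Let $|\sigma-\omega^1|\le c/2$, with $c$ as in \eqref{gap}. In the first $N$ equations, the derivative in $v$ is $B^1-\sigma B^0+O(\delta)$, which is uniformly invertible, and the constant term is $O(\delta)$. The contraction principle gives a solution $v(\sigma)=O(\delta)$, continuous in $\sigma$. The last equation then reads $\frac\varsigma2(\omega^1-\sigma)+O(\delta)=0$. It has a root by the intermediate value theorem.

Now let $P'=P-(1-s)\Delta(v)$, so that $Z_s=(1-s)G_\psi(sv)+sP'$. We have
\[
P'=G_B\big(-(1-s)v\big)+\varsigma\sD_*+Z+O(\delta^2),
\]
hence $P'\in\cR(\psi)$ by Lemma \ref{ball}. Also $G_\psi(sv)-P'=\Delta(v)-P+G_\psi(0)$ and $\mathcal D_{P'}(sv)=\varsigma/2+O(\delta)$. Thus $(sv,\sigma)$ is a connection of $P'$, and Lemma \ref{flex}(ii) concludes the proof.
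\end{proof}

\subsection{Perturbation property}
The following property is all that the later sections use.

\begin{definition}\label{relax}
Let $\theta,\kappa\in(0,1]$. A system $\phi\in\cS$ is $(\theta,\kappa)$-relaxable if there are a system $\bar\phi\in\cS$, with fluxes $\bar F,\bar q$, and a function $Q\in C^1(\R^N;\R^d)$, such that:
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\|\bar\phi-\phi\|\le1$ and $|\nabla Q(U)|\le\kappa\jp U/(2\Lambda_0)$;
\item for all $U\in\R^N$ and $S\in\R^{N\times d}$ with $|S|\le\kappa\jp U$, the matrix $\mathcal Z(U,S)$ with columns
\[
\mathcal Z^0=\big(U,\ (1+\theta)\eta\big),\qquad\mathcal Z^j=\big(\bar F^j+S^j,\ (1+\theta)(\bar q^j+W\cdot S^j)+Q^j\big)
\]
belongs to $\cR(\phi)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop relax}
Under \eqref{H}, the system $\phi$ is $(\theta,L\theta)$-relaxable for every $0<\theta\le T^2\epsilon^2$, where $L=c\delta/(T^2\epsilon)$.
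\end{proposition}

\begin{proof}
Let $s=\theta/(T^2\epsilon^2)$, so that $\kappa=L\theta=cs\delta\epsilon$. Take
\[
\bar\phi=\phi-s\,h_{\delta,\epsilon},\qquad Q^j=\theta\big(\eta\,\omega^j(B(W))-\bar q^j\big).
\]
By \eqref{H}, $|\nabla Q|\le C\theta\mu\epsilon^{-1}\jp U$. Since $\mu\ll\delta/T^2$, this and \eqref{hb} give (i).

For (ii), use the variables attached above to the state $U_0$. We have
\[
\mathcal Z(U_0,S)=G_{\hat\phi}(W_0)+\cT_{W_0,\ell}\big[(1-s)G_\psi(0)+s(\varsigma\sD_*+Z)\big],
\]
where $Z^0=0$ and $sZ^j=(S^j/\ell,\ \theta W_0\cdot S^j/\ell^2)$. Since $\ell$ is comparable to $\epsilon\jp{U_0}$ and $\theta\le\epsilon$, we get $s|Z|\le C\kappa/\epsilon$. Hence $|Z|\le c_1\delta/2$ if the constant in $L$ is small. Lemma \ref{dilute} and \eqref{inv} give (ii).
\end{proof}

\section{Regularization and convex integration}\label{s3}

We now pass from fields with values in $\cR(\phi)$ to exact solutions. The fields are only assumed to be measurable, provided that their values stay in a convex set.

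\begin{lemma}\label{ci}
Let $\Omega\subset\R^{1+d}$ be an open ball, $\mathcal C\subset\cR(\phi)$ a compact convex set, and $\varepsilon>0$. Let $Z:\Omega\to\mathcal C$ be measurable, with $\Div Z=(0,-\mathfrak m)$ for a finite measure $\mathfrak m\ge0$ on $\Omega$. Then there are a smooth field $Z^\sharp$ on $\Omega$ with $\dist(Z^\sharp,\mathcal C)\le\varepsilon$, a finite measure $\mathfrak m^\sharp\ge0$ on $\Omega$, and infinitely many bounded fields $Z':\Omega\to K_\phi$, such that in $\R^{1+d}$
\[
\Div\big(\mathbf 1_\Omega(Z^\sharp-Z)\big)=(0,\mathfrak m-\mathfrak m^\sharp),\qquad\Div\big(\mathbf 1_\Omega(Z'-Z^\sharp)\big)=0 .
\]
\end{lemma}

\begin{proof}
{\bf Step 1: regularization.} Let $\Omega$ have center $y_0$ and radius $R$, and put $\rho(y)=\varepsilon'(R^2-|y-y_0|^2)$. For $\varepsilon'$ small and $|e|\le1$, the map $\Phi_e(y)=y+\rho(y)e$ is a diffeomorphism of $\overline\Omega$ which fixes the boundary. Let $Z_e=(Z\circ\Phi_e)\operatorname{cof}D\Phi_e$. For any smooth function $\zeta$, a change of variables gives
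\[
\int_\Omega(Z_e-Z)\nabla\zeta=\int_\Omega Z\,\nabla(\zeta\circ\Phi_e^{-1}-\zeta)=\Big(0,\int_\Omega(\zeta\circ\Phi_e^{-1}-\zeta)\,d\mathfrak m\Big).
\]
The last step is valid because $\zeta\circ\Phi_e^{-1}-\zeta$ vanishes on $\partial\Omega$. Define $Z^\sharp$ and $\mathfrak m^\sharp$ by averaging $Z_e$ and $(\Phi_e^{-1})_\#\mathfrak m$ against a smooth probability density in $e$, compactly supported in the unit ball. Then $Z^\sharp$ is smooth in $\Omega$, since $\rho>0$ there. Its distance to $\mathcal C$ is $O(\varepsilon')$, since $\mathcal C$ is convex. For $\varepsilon'$ small, $Z^\sharp$ takes values in a flexible set $\cO$.

{\bf Step 2: oscillations.} Let $M\xi=0$ with $|\xi|=1$, let $g$ be smooth and periodic, and let $\chi$ be a cut-off function. If $M_i$ is the $i$-th row of $M$, the field with rows
\[
\Div\big(k^{-1}\chi\,g(k\,\xi\cdot y)\,(M_i\otimes\xi-\xi\otimes M_i)\big)
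\]
is divergence free and equals $\chi\,g'(k\,\xi\cdot y)M+O(1/k)$. Taking $g'$ close to a two-valued function realizes one splitting.

We iterate this on small balls where the field is nearly constant, using that $\cO$ is open, as in \cite[Section 3]{MS}. For any laminate $\pi$ in $\cO$ with barycenter $P$, we obtain a smooth divergence free field $\widetilde Z$, compactly supported in the unit ball, such that $P+\widetilde Z$ takes values in $\cO$ and has a distribution as close to $\pi$ as we wish. Since $\cO$ is flexible, we can make the mean of $|\widetilde Z|$ at least $\frac12\dist(P,K_\phi)$. Rescaled copies of $\widetilde Z$ have the same properties, and they have mean zero.

{\bf Step 3: Baire category.} Let $X_0$ be the set of divergence free $\widetilde Z\in C_c^\infty(\Omega;\M)$ such that $Z^\sharp+\widetilde Z$ takes values in $\cO$. Its weak-$*$ closure $X$ in $L^\infty$ is a compact metrizable space. Let $\widetilde Z\in X_0$. Add the fields of Step 2 on finitely many small disjoint balls, on which $Z^\sharp+\widetilde Z$ is nearly constant and which nearly cover $\Omega$. This gives $\widetilde Z_n\in X_0$ converging weak-$*$ to $\widetilde Z$, with
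\[
\liminf_n\|\widetilde Z_n-\widetilde Z\|_{L^1(\Omega)}\ge\frac14\int_\Omega\dist(Z^\sharp+\widetilde Z,K_\phi)\,dy .
\]
The identity map from $X$ to $L^1$ is a pointwise limit of mollifications, so it is continuous on a residual set. At a point of continuity $\widetilde Z$, the last inequality and a diagonal argument show that $Z'=Z^\sharp+\widetilde Z\in K_\phi$ a.e., exactly as in \cite{DS1,CVY}. Finally, $X$ has no isolated points because $\cO$ is open. So this residual set is infinite.
\end{proof}

\section{Application to a dense set of data}\label{s4}

We treat parameters that depend on time, since Section \ref{s5} requires them. Fix $\phi\in\cS$ and a locally finite partition of $(0,\infty)$ into intervals. On each open interval $I$ of the partition, we are given $(\theta,\kappa)$ for which $\phi$ is relaxable, together with $\bar\phi$ and $Q$ as in Definition \ref{relax}. We call $I\times\T^d$ a \emph{slab}.

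\subsection{Entropy compatible subsolutions}

\begin{proposition}\label{sub}
For every $U^0\in L^2(\T^d)$ there are $U\in L^\infty(\R_+;L^2(\T^d))$ and $S$, with $|S|\le\kappa\jp U$, such that:
\begin{enumerate}[label={\upshape(S\arabic*)}]
\item $\partial_tU+\Div(\bar F(U)+S)=0$ and $U|_{t=0}=U^0$, in the weak sense;
\item for all $t>0$,
\[
\int_{\T^d}\eta(U(t))\,dx+\Lambda_0^{-1}\int_0^t\kappa\,|DU(t')|(\T^d)\,dt'\le\int_{\T^d}\eta(U^0)\,dx ;
\]
\item in each slab, the last row of $\mathcal Z(U,S)$ has nonpositive divergence;
\item for a.e.\ point $y_0$, we have $\|U-U(y_0)\|_{L^\infty(B_r(y_0))}\to0$ as $r\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: approximation.} For $0<\nu<1$ let $|\nabla U|_\nu=(\nu^2+|\nabla U|^2)^{1/2}$. Consider
\[
\partial_tU+\Div\big(\bar F(U)+S\big)=\nu\Delta U,\qquad S=-\kappa\jp U\frac{\nabla U}{|\nabla U|_\nu},\qquad U|_{t=0}=U^0 .
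\]
The total flux is measurable in $t$, continuous with linear growth in $(U,\nabla U)$, and strongly monotone in $\nabla U$. The Galerkin and monotonicity method \cite{Li} gives a global solution $U^\nu\in C_tL^2_x\cap L^2_{t,\rm loc}H^1_x$. We omit the index $\nu$ when no confusion is possible.

For $\Phi\in C^2(\R^N)$ with bounded Hessian, the chain rule gives
\begin{multline}\label{chain}
\partial_t\Phi(U)+\nabla\Phi\cdot\Div\bar F(U)+\Div\big(\nabla\Phi\cdot(S-\nu\nabla U)\big)\\
=-\Big(\nu+\frac{\kappa\jp U}{|\nabla U|_\nu}\Big)\sum_jD^2\Phi(\partial_jU,\partial_jU).
\end{multline}
For $\Phi=\eta$, the second term is $\Div\bar q(U)$, and the right-hand side is at most
\begin{equation}\label{diss}
-\Lambda_0^{-1}\big(\nu|\nabla U|^2+\kappa\jp U(|\nabla U|-\nu)\big).
\end{equation}
On bounded time intervals, we thus have uniform bounds for $U$ in $L^\infty_tL^2_x$, for $\sqrt\nu\,\nabla U$ in $L^2$, and for $\partial_tU$ in $L^2_tH^{-1}_x$.

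On compact time intervals away from $t=0$, the product $\jp U|\nabla U|$ is also bounded in $L^1$. By the Aubin--Lions lemma, $U^\nu$ is precompact in $L^1$ there. Moreover $\jp U^2$ is bounded in $L^\infty_tL^1_x\cap L^1_tW^{1,1}_x\subset L^{1+1/d}$. Along a subsequence, therefore, $U^\nu\to U$ strongly in $L^2$ on bounded time intervals, and weakly in $L^2(\T^d)$ at each time. Also $S^\nu\rightharpoonup S$ weakly in $L^2$ on bounded time intervals, with $|S|\le\kappa\jp U$.

Properties (S1) and (S2) follow. For (S3), multiply \eqref{chain} with $\Phi=\eta$ by $1+\theta$, and add $\Div Q(U)$ to both sides. We have $|\Div Q(U)|\le\kappa\jp U|\nabla U|/(2\Lambda_0)$, which is absorbed by \eqref{diss}. Letting $\nu\to0$ gives (S3).

{\bf Step 2: truncations of the relative entropy.} We work in one slab. Fix a state $U_*$, let $W_*=\nabla\eta(U_*)$, and set
\[
z=\eta(U)-\eta(U_*)-W_*\cdot(U-U_*),\qquad q_*=\bar q(U)-\bar q(U_*)-W_*\cdot\big(\bar F(U)-\bar F(U_*)\big).
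\]
In this step, $C$ depends only on $\Lambda_0$ and $\|\phi\|$. As functions of $U$, these quantities satisfy
\[
C^{-1}|U-U_*|^2\le z\le C|U-U_*|^2,\qquad|q_*|\le Cz,\qquad|\nabla_Uz|+|\nabla_Uq_*|\le C\sqrt z .
\]
Let $0<k<k_*$, where $k_*$ is chosen below. Let $\Gamma$ be smooth and convex, with $\Gamma=0$ on $(-\infty,k]$ and $\Gamma'=1$ on $[k_*,\infty)$. Take $\Phi=\Gamma(z)$ in \eqref{chain}. Since $D^2\Phi\ge\Gamma'(z)D^2\eta$, the right-hand side is at most
\[
-\Lambda_0^{-1}\kappa\jp U\,\Gamma'(z)\,(|\nabla U|-\nu).
\]

The hyperbolic term is $\Gamma'(z)\Div q_*$. Choose a smooth function $0\le\chi\le1$, with $\chi=0$ on $(-\infty,k_*]$, $\chi=1$ on $[2k_*,\infty)$ and $|\chi'|\le2/k_*$. Because $\Gamma'=1$ on the support of $\chi$,
\[
\Gamma'(z)\Div q_*=\Div\big(\chi(z)q_*\big)+\Gamma'(z)\Div\big((1-\chi(z))q_*\big).
\]
The last term is bounded by $C\sqrt{k_*}\,\Gamma'(z)|\nabla U|$. We fix $k_*$ so that $C\sqrt{k_*}\le\kappa/(2\Lambda_0)$, and absorb it in the dissipation.

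The remaining dissipation controls $|\nabla\Gamma(z)|$, since $\sqrt z\le C\jp{U_*}\jp U$. The flux $\chi q_*+\nabla\Phi\cdot S$ is bounded by a constant times $(1+z)\mathbf 1_{\{z\ge k\}}$. Multiply by a test function $\zeta\ge0$ supported in the slab, and integrate up to an arbitrary time. Let $\nu\to0$, and then let $\Gamma\to(\cdot-k)_+$. For the limit $U$ we obtain
\begin{equation}\label{cacc}
\esssup_t\int\zeta\,(z-k)_+\,dx+\iint\zeta\,d|D_x(z-k)_+|\,dt\le C_*\iint|\nabla_{t,x}\zeta|\,(1+z)\mathbf 1_{\{z\ge k\}}\,dx\,dt
\end{equation}
for all $0<k<k_*$. Here $C_*$ depends only on $U_*,\kappa,\Lambda_0$ and $\|\phi\|$.

{\bf Step 3: De Giorgi iteration.} Let $y_0$ be a Lebesgue point of $U$ in the $L^2$ sense, lying in a slab, and take $U_*=U(y_0)$. Fix $k<k_*$. Inequality \eqref{cacc} is invariant under dilations of $(t,x)$. After dilating about $y_0$, we may assume that it holds in the unit ball $B_1$, and that $\int_{B_1}z$ is as small as we wish.

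Let $\Omega_n$ be the ball of radius $(1+2^{-n})/2$, and set
\[
k_n=k(1-2^{-n-1}),\qquad k_n'=\frac{k_n+k_{n+1}}2,\qquad J_n=\int_{\Omega_n}(z-k_n)_+\,dy .
\]
Choose $0\le\zeta\le1$ supported in $\Omega_n$, equal to $1$ on $\Omega_{n+1}$, with $|\nabla\zeta|\le C2^n$. Put $g=\zeta\,(z-k_n')_+$. From now on, $C$ may also depend on $k$ and $C_*$. We have $(1+z)\mathbf 1_{\{z\ge k_n'\}}\le C2^n(z-k_n)_+$. So \eqref{cacc}, at the level $k_n'$, yields
\[
\esssup_t\int g\,dx+\int|D_xg(t)|(\R^d)\,dt\le C4^nJ_n .
\]
At points of $\Omega_{n+1}$ where $z>k_{n+1}$, we have $g\ge2^{-n-3}k$. The inequalities of H\"older, Sobolev and Chebyshev give
\[
J_{n+1}\le\int\|g(t)\|_{L^{d/(d-1)}}\,\big|\{g(t)\ge2^{-n-3}k\}\big|^{1/d}\,dt\le C^{n+1}J_n^{1+1/d}.
\]
If $J_0$ is small enough, then $J_n\to0$. Hence $z\le k$ a.e.\ in $B_{1/2}$. Since $k$ is arbitrary, (S4) follows.
\end{proof}

\subsection{Convex integration}

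\begin{proposition}\label{sol}
Let $U$ be given by Proposition \ref{sub}. There is a global weak solution $U'$ of \eqref{cl} with datum $U^0$, such that $\partial_t\eta(U')+\Div q(U')\le0$ in each slab, and
\begin{equation}\label{excess}
\int_{\T^d}\eta(U'(t))\,dx\le(1+2\theta)\int_{\T^d}\eta(U(t))\,dx\qquad\text{for a.e. }t .
\end{equation}
For any $0<t_1<t_2$, infinitely many such solutions coincide with $U'$ outside $(t_1,t_2)\times\T^d$.
\end{proposition}

\begin{proof}
Let $Z=\mathcal Z(U,S)$, and let $y_0$ be a point of a slab at which (S4) holds. The set of matrices $\mathcal Z(U(y_0),S')$ with $|S'|\le\kappa\jp{U(y_0)}$ is a compact convex subset of $\cR(\phi)$. So is a small closed neighborhood $\mathcal C$ of it. By (S4), $Z$ takes values in $\mathcal C$ on all small balls centered at $y_0$. By (S1) and (S3), Lemma \ref{ci} applies on these balls. Since $\eta\ge1$, we can take the neighborhood, the balls and $\varepsilon$ so small that the entry $E^0$ of $Z^\sharp$ is at most $(1+2\theta)\eta(U)$ a.e.

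By Vitali's theorem, countably many such balls $\Omega_i$, with disjoint closures, cover almost all of $\R_+\times\T^d$. We may arrange that every strip $(t_1,t_2)\times\T^d$ contains one of them. Indeed, the balls can be selected finitely many at a time. Finitely many disjoint small closed balls never cover a strip, so at the $n$-th stage we can add a ball in the $n$-th strip with rational endpoints.

On each $\Omega_i$ choose a field $Z'$ given by Lemma \ref{ci}. This defines $Z'=G_\phi(\nabla\eta(U'))$ a.e. The field $\mathbf 1_{\Omega_i}(Z'-Z^\sharp)$ is divergence free and compactly supported. So its column $0$ has zero integral in $x$ for a.e.\ $t$. Summing over $i$ gives \eqref{excess}. By (S2), $U'\in L^\infty_tL^2_x$, and hence $Z'$ is integrable on bounded time intervals.

Each partial sum $Z+\sum_{i\le n}\mathbf 1_{\Omega_i}(Z'-Z)$ satisfies the $N$ conservation laws with datum $U^0$. Its last row has nonpositive divergence in each slab. Both properties pass to the limit $n\to\infty$ by dominated convergence. For the last assertion, change the choice of $Z'$ in a ball contained in $(t_1,t_2)\times\T^d$. Distinct choices give distinct $U'$, since $U'$ determines $Z'$.
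\end{proof}

\subsection{Density of wild data for generic systems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tilde\phi\in\cS^\infty\cap\cS_*$. Such systems are dense in $\cS_*$. Choose $\Lambda$ so that $(D^2\phi^0,D^2\tilde\phi)$ takes values in $\mathcal B$. For every small $\delta$, and then every small $\epsilon$, all systems in the open ball of radius $\mu$ about $\tilde\phi+h_{\delta,\epsilon}$ satisfy \eqref{H}. By \eqref{hb}, they lie within $C\delta$ of $\tilde\phi$, and so in $\cS_*$ if $\delta$ is small. The union $\mathcal G$ of all these balls is open and dense in $\cS_*$.

Let $\phi\in\mathcal G$ and $U^0\in L^2$. By Proposition \ref{prop relax}, $\phi$ is $(\theta,L\theta)$-relaxable for all small $\theta$. Apply Proposition \ref{sol} with the single interval $I=(0,\infty)$. The solution $U'$ satisfies the local entropy inequality for $t>0$. Moreover
\[
\int\eta(U'(t))\,dx\le(1+2\theta)\int\eta(U^0)\,dx,\qquad U'(t)\rightharpoonup U^0\quad\text{as }t\to0 .
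\]
By the uniform convexity of $\eta$,
\[
\limsup_{t\to0}\|U'(t)-U^0\|_{L^2}^2\le4\Lambda_0\,\theta\int\eta(U^0)\,dx .
\]
Choose $\theta$ so that the right-hand side is less than $\varepsilon^2$. Then choose a small Lebesgue point $t_0>0$ of the map $t\mapsto U'(t)\in L^2$, so that $\widetilde U^0=U'(t_0)$ is within $\varepsilon$ of $U^0$.

As $t_0$ is a Lebesgue point, the averages of $\eta(U'(t))$ over $(t_0,t_0+r)$ converge to $\eta(\widetilde U^0)$ in $L^1$ as $r\to0$. Therefore $U'(t_0+\cdot)$ satisfies \eqref{local}, including the initial term. It is a global entropy solution with datum $\widetilde U^0$. By Proposition \ref{sol}, we can modify $U'$ in infinitely many ways in $(t_0+\tau/2,t_0+\tau)\times\T^d$. Each modification gives another entropy solution with the same datum.
\end{proof}

\section{Application to arbitrary data}\label{s5}

In \eqref{friction}, the dissipation rate is at least of order $L\theta$ as long as $U$ stays away from constants. So the available entropy excess $\theta$ doubles in a time of order $1/L$. We now make $L$ grow so fast, as $\theta\to0$, that infinitely many doublings take a finite time.

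\subsection{Oscillations at infinitely many scales}

\begin{lemma}\label{multi}
There is a dense set $\mathcal G'\subset\cS_*$ such that every $\phi\in\mathcal G'$ is $(2^{-n},2^{-n}L_n)$-relaxable for all large $n$, with $\sum_n1/L_n<\infty$.
\end{lemma}

\begin{proof}
Let $\tilde\phi\in\cS^\infty\cap\cS_*$. Choose $\Lambda$ so that the Hessians of all smooth systems near $\tilde\phi$ take values in $\mathcal B$. Given a small $\delta_1$, define inductively
\[
T_k=\delta_k^{-a},\qquad\mu_k=T_k^{-12},\qquad\epsilon_k=\delta_{k+1}=\mu_k^2 .
\]
Let $h_k=h_{\delta_k,\epsilon_k}$ and $\phi=\tilde\phi+\sum_kh_k$. By \eqref{hb}, the series converges in $\cS$, and $\|\phi-\tilde\phi\|\le C\delta_1$. These systems form a dense set $\mathcal G'$.

For each $k$, condition \eqref{H} holds with parameters $\delta_k,\epsilon_k$, with $\tilde\phi+\sum_{i<k}h_i$ in place of $\tilde\phi$, and with $f=\sum_{i>k}h_i$. Indeed, $\|f\|\le C\mu_k^2\le\mu_k$. For $k\ge2$, the product $\epsilon_k\jp W|D^3(\tilde\phi+\sum_{i<k}h_i)|$ is at most $C\epsilon_k/\epsilon_{k-1}=C\mu_k^2/\delta_k\le\mu_k$. For $k=1$ the required bound holds because $\delta_1$ is small.

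When $T_{k+1}^2\epsilon_{k+1}^2<2^{-n}\le T_k^2\epsilon_k^2$, Proposition \ref{prop relax} gives the assertion with
\[
L_n=c\,\delta_k/(T_k^2\epsilon_k)\ge\epsilon_k^{-1/2}.
\]
Since $\epsilon_{k+1}=\epsilon_k^{24a}$, there are at most $C\log(1/\epsilon_k)$ such values of $n$. Thus $\sum_n1/L_n\le C\sum_k\epsilon_k^{1/2}\log(1/\epsilon_k)<\infty$.
\end{proof}

\subsection{Global solutions for all initial data}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\phi\in\mathcal G'$, let $U^0$ be non-constant, and put $\mathcal E^0=\int\eta(U^0)\,dx$. Choose a smooth matrix field $\zeta$ with $\int U^0\cdot\Div\zeta\,dx=2$. Let $U$ be given by Proposition \ref{sub}, for any partition and any parameters. By (S1) and (S2), the function $t\mapsto\int U(t)\cdot\Div\zeta\,dx$ is Lipschitz, with a constant independent of these choices. So there are $c_0,t_*>0$, depending only on $U^0$ and $\phi$, such that
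\begin{equation}\label{lower}
|DU(t)|(\T^d)\ge c_0\qquad\text{for }0<t<t_* .
\end{equation}

Let $A=4\Lambda_0\mathcal E^0/c_0$ and $t_n=A\sum_{i\ge n}1/L_i$. Choose $n_0$ so large that $t_{n_0}<\min(t_*,\tau)$. Use the partition
\[
I_{n_0}=(t_{n_0+1},\infty),\qquad I_n=(t_{n+1},t_n)\quad\text{for }n>n_0,
\]
with $\theta=2^{-n}$ and $\kappa=2^{-n}L_n$ on $I_n$. For $t\in I_n$, keep in (S2) only the dissipation over the preceding interval $I_{n+1}$, whose length is $A/L_{n+1}$. By \eqref{lower},
\[
\int\eta(U(t))\,dx\le\mathcal E^0-\Lambda_0^{-1}c_0A\,2^{-n-1}=(1-2\theta)\,\mathcal E^0 .
\]
By \eqref{excess}, the infinitely many weak solutions of Proposition \ref{sol} satisfy
\[
\int\eta(U'(t))\,dx\le(1+2\theta)(1-2\theta)\,\mathcal E^0\le\mathcal E^0\qquad\text{for a.e. }t .
\]
They are therefore admissible, and they have the datum $U^0$. They satisfy the local entropy inequality in the last slab, which contains $(\tau,\infty)\times\T^d$.
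\end{proof}

\end{document}
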